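\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{problem}{Problem}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{para}[subsection]{}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\Pat}{\mathcal P}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\Chara}{\operatorname{Char}_{\rm aff}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}

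\begin{document}

\title[Realization of weighted graphs]{Realization of weighted graphs, and affine surfaces with a given fundamental group at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the smooth complex affine surfaces with a given fundamental group at infinity form finitely many families, and that every variety over $\Q$ is birational to the moduli space of all such surfaces, for a suitable group. We also give an algorithm which decides whether a connected weighted graph comes from an algebraic surface.
\end{abstract}

\maketitle

A \emph{weighted graph} is a finite simple graph with an integer attached to each vertex. It is \emph{geometric} if it is the dual graph of a simple normal crossing divisor with rational components on a smooth projective surface, the weights being the self-intersection numbers. Such graphs arise when one completes an affine surface. The boundary graph is then well defined up to blowing-up and blowing-down, and over $\C$ it determines the fundamental group at infinity.

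Daigle \cite{Dai} classified weighted forests up to these two operations, and found all geometric linear chains. To pass from graphs back to surfaces one has to answer two more questions. Which graphs are geometric? And how many surfaces share a given graph?

We treat the second question in a stronger, topological form. Ramanujam \cite{Ram} characterized the affine plane by its topology at infinity, where the fundamental group is trivial. Theorem~\ref{Finite} deals with an arbitrary group:
\begin{quote}\it
For every group $\Gamma$, the smooth complex affine surfaces whose fundamental group at infinity is isomorphic to $\Gamma$ form finitely many families.
\end{quote}
In particular, a topological $4$-manifold carries only finitely many families of affine algebraic structures. For projective surfaces this is false, as the Dolgachev surfaces show.

The families are as arbitrary as they could be. Theorem~\ref{Birational} says:
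\begin{quote}\it
Let $Z$ be an integral variety over $\Q$. There are a group $\Gamma$, a dense open set $U\subseteq Z$ and a family of surfaces over $U$, such that every smooth complex affine surface with fundamental group $\Gamma$ at infinity is isomorphic to exactly one complex fibre, and no other surface occurs.
\end{quote}
No free parameters are added to $Z$. For instance, given a number field $K$, some group belongs to exactly $[K:\Q]$ affine surfaces, and these are Galois conjugate.

The first question is Problem~\ref{Decision}. Section~\ref{SecGraph} solves it for all connected weighted graphs, by an algorithm. When the intersection form takes a positive value, the algorithm finds all characteristics in which the graph is geometric, and all those in which it bounds an affine surface. A numerical criterion like the one for chains cannot be expected. By \ref{Stable}, already for trees the problem contains the solvability of an arbitrary system of polynomial equations, and every finite set of primes, as well as its complement, is the set of characteristics of some tree. Disconnected graphs are not treated.

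Sections \ref{SecGraph} and \ref{SecGroup} prove the finiteness results. Section~\ref{SecTrees} contains the main construction, a weighted tree which determines a prescribed line arrangement, and Section~\ref{SecUniv} draws the consequences. Readers interested only in graphs may skip Section~\ref{SecGroup} and part (3) of \ref{Moduli}.

\medskip
\noindent\textbf{Acknowledgements.}
Geometric chains are described in Section~7 of \cite{Dai}. The classification of graphs was extended beyond forests in \cite{FKZ}, and birationally rigid graphs are studied in \cite{PZ}. Finite fundamental groups at infinity are the subject of \cite{GS}. The relation between a graph and its boundary $3$-manifold is due to Neumann \cite{Ne1,Ne2}, and our \ref{Reduced} and \ref{Completion} are convenient forms of his theory. Result \ref{Bound} is of the same kind as the theorems of \cite{MM,KM}, and uses Mumford's argument with a decreasing $h^1$ \cite{Mu1}. We prove it because we need computable bounds in all characteristics, for divisors which may not be ample. A local analogue of finiteness, for Milnor fibres, appears in \cite{BNP}. Negative semidefinite graphs were settled by Winters \cite{Win}.

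The universality of line arrangements goes back to von Staudt and Mn\"ev \cite{Mn,Laf,LV}, and Vakil \cite{Vak} transferred it to many moduli spaces. Repeated blowing-up along the branches of a plane curve is used in \cite{dJvS}, and for line arrangements in \cite{PS}. What is needed here, and what we have not found elsewhere, is control of \emph{all} realizations of a tree. A tree does not record the intersection points of the lines, and we have to show that it forces them nevertheless.

\section{Basic definitions and facts}

\begin{para}
The ground field $k$ is algebraically closed unless we say otherwise. An NC-divisor on a smooth surface is a reduced curve whose singularities are ordinary double points. It is an SNC-divisor if its components are smooth.

A \emph{decorated graph} $\GG$ is a finite nonempty graph without loops, possibly with multiple edges, in which each vertex $v$ has a weight $w_v\in\Z$ and a genus $g_v\ge0$. A weighted graph is regarded as a decorated graph with all genera zero. The \emph{intersection form} of $\GG$ is given by $v\cdot v=w_v$ and, for $u\ne v$, by letting $u\cdot v$ be the number of edges joining $u$ to $v$.

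A \emph{realization} of $\GG$ is a smooth connected projective surface $X$ with an SNC-divisor $D=\sum D_v$, such that $D_v$ is irreducible of genus $g_v$ and $D_u\cdot D_v=u\cdot v$ for all $u,v$. It is \emph{affine} if $X\setminus D$ is affine. We often give a vertex and its curve the same name. Let $\Char(\GG)$ (resp.\ $\Chara(\GG)$) be the set of characteristics of the algebraically closed fields over which $\GG$ has a realization (resp.\ an affine one).

A \emph{family} of realizations over a noetherian scheme $B$ is a smooth projective $B$-scheme with relative effective divisors indexed by the vertices, whose geometric fibres are realizations. A \emph{family of affine surfaces} is obtained by removing the divisors from a family of affine realizations over a connected base. Over $\C$ its members are diffeomorphic.
\end{para}

\begin{para}\label{Positive}
Let $\GG$ be connected and let $\lambda$ be the largest eigenvalue of its intersection matrix. By the Perron--Frobenius theorem, $\lambda$ is simple and has an eigenvector with positive entries. Hence there is $H=\sum h_vv$, with positive integers $h_v$, such that every $H\cdot v$ has the sign of $\lambda$. One can find $H$ by trial.

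We call $\GG$ \emph{positive} if it is connected and $\lambda>0$. In a realization of a positive graph, $H$ is a nef divisor with $H^2>0$. By Nakai's criterion, the realization is affine if and only if every curve in $X$ meets $D$, if and only if $H$ is ample.

The boundary of a smooth affine surface supports an ample divisor \cite{Goo}, so its graph is positive. By the Hodge Index Theorem, a graph which has a realization has at most one positive eigenvalue.
\end{para}

\begin{para}\label{Rulings}
We recall some facts on rulings (see \cite{Miy}). A smooth rational curve of self-intersection $0$ on $X$ is a fibre of a $\PP^1$-fibration. A singular fibre is an SNC tree of rational curves of negative self-intersection, and it contains a $(-1)$-curve. Such a curve meets at most two other components of the fibre, and only one if it has multiplicity one. A proper subset of the components of a fibre is negative definite. Given a component of multiplicity one, all the others can be blown down.

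Let $v$ be a smooth rational component of weight $0$ of an NC-divisor $D$, meeting the rest of $D$ in one or two points. An \emph{elementary transformation} blows up a point of $v$ and then blows down $v$. If $v$ has degree one, such transformations give its neighbor any desired weight. If $v$ has degree two and distinct neighbors, they give one of the neighbors any desired weight, keeping the sum of the two weights. The rest of the graph and the surface $X\setminus D$ are unchanged.
\end{para}

\section{Surfaces with a given graph}\label{SecGraph}

\begin{problem}\label{Decision}
Decide whether a given connected weighted graph is geometric.
\end{problem}

The following is the basis of both the solution and the finiteness theorem.

\begin{proposition}\label{Bound}
Let $\GG$ be a positive decorated graph and let $H$ be as in \ref{Positive}. One can compute an integer $n_1$ with the following property. For each realization $(X,D)$ of $\GG$, in any characteristic, there is $n\le n_1$ such that:
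\begin{enumerate}
\item $|nH|$ has no base points, and the associated morphism $\varphi$ is a closed immersion over a neighborhood of the hyperplane which cuts out $nH$;
\item if the realization is affine, $\varphi$ is a closed immersion.
\end{enumerate}
\end{proposition}

\begin{proof}
The number $K_X\cdot H$ is determined by $\GG$, by adjunction. Choose divisors $0=\Delta_0<\Delta_1<\dots<\Delta_e=2H$, one of which is $H$, such that $\Delta_{j+1}-\Delta_j$ is a component $D_{v_j}$. They give filtrations of $\OO_H$ and $\OO_{2H}$ with quotients $\OO_{D_{v_j}}(-\Delta_j)$. Choose $n_0\ge1$ such that
\[
n_0H^2>K_X\cdot H\qquad\text{and}\qquad (n_0H-\Delta_j)\cdot D_{v_j}\ge 2g_{v_j}+1\quad(0\le j<e).
\]
Let $n\ge n_0$. Then $H^2(X,nH)=0$ because $H$ is nef, and $H^1$ vanishes for $\OO_H(nH)$ and for $\OO_{2H}(nH)$. If $I\subset\OO_{2H}$ is an ideal of colength at most two, then $I(nH)$ is filtered by line bundles of degree at least $2g_{v_j}-1$, so $H^1(I(nH))=0$. Hence $\OO_{2H}(nH)$ is very ample.

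Next we show that $\chi(\OO_X)\ge-g$, where $g=\sum g_v$. Let $J$ be the subgroup of $\operatorname{Alb}X$ generated by the images of the Jacobians of the $D_v$. The map $X\to(\operatorname{Alb}X)/J$ is constant on the connected curve $D$. The pull-back of an ample class is nef and orthogonal to $H$, hence numerically trivial by the Hodge Index Theorem. So the map is constant, and $q=\dim\operatorname{Alb}X\le g$. If $X$ is birationally ruled then $\chi(\OO_X)=1-q$. Otherwise its minimal model has $K^2\ge0$ and $b_1=2q$, and Noether's formula gives $12\chi(\OO_X)\ge c_2\ge3-4q$. The claim follows.

The filtration of $\OO_H$ gives a computable upper bound for
\[
h^0(X,n_0H)\le 1+\sum_{i=1}^{n_0}h^0(\OO_H(iH)).
\]
By Riemann--Roch we can therefore compute $b\ge0$ with $h^1(X,n_0H)\le b$. The sequence $h^1(X,nH)$, $n\ge n_0$, is nonincreasing, because $H^1(\OO_H(nH))=0$. So there is $n$ with $n_0+2\le n\le n_0+2b+2$ and $h^1((n-2)H)=h^1(nH)$. For this $n$ the restriction
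\[
H^0(X,nH)\longrightarrow H^0(\OO_{2H}(nH))
\]
is surjective. Thus $|nH|$ has no base point on $D$, hence none at all, and $\varphi$ embeds $2H$. Now $D$ is the inverse image of a hyperplane, and $2H$ has the same tangent space as $X$ at every point of $D$. So the fibre of $\varphi$ through a point of $D$ is one reduced point. As $\varphi$ is proper, (1) follows.

Suppose that the realization is affine. Then $A=nH$ is ample and globally generated. Filtering $\OO_A$ by twists of $\OO_H$ gives $H^1(\OO_A(iA))=0$ for $i\ge2$. By Castelnuovo--Mumford regularity \cite[Lecture 14]{Mu1}, the maps
\[
H^0(X,A)\otimes H^0(\OO_A(iA))\longrightarrow H^0(\OO_A((i+1)A))\qquad(i\ge3)
\]
are surjective. If $h^1((i-1)A)=h^1(iA)$ for some $i\ge3$, then $H^0(X,iA)\to H^0(\OO_A(iA))$ is surjective, and so the same holds for all larger $i$. The sequence $h^1(iA)$ is then constant from that point on, hence zero by Serre vanishing. It follows that $h^1(iA)=0$ for $i\ge b+2$. So $\OO_X$ is $(b+3)$-regular with respect to $A$, and $(b+3)A$ is normally generated, hence very ample. We may take $n_1=(b+3)(n_0+2b+2)$.
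\end{proof}

\begin{corollary}\label{Families}
The complex affine realizations of a decorated graph are the fibres of finitely many families over connected varieties.
\end{corollary}

\begin{proof}
If there is one, the graph is positive. By \ref{Bound}, $X$ and the $D_v$ are smooth subvarieties of bounded degree in a fixed projective space. So they are parametrized by a subset of a finite union of products of Hilbert schemes. In the closed subscheme where $D_v\subset X$, smoothness, normal crossings and the ampleness of $H$ are open conditions, and the graph is locally constant.
\end{proof}

\begin{theorem}\label{Compute}
Let $\GG$ be a positive weighted graph. The existence of a realization, or of an affine realization, over $k$ depends only on the characteristic of $k$. Each of $\Char(\GG)$ and $\Chara(\GG)$ is a finite set of primes or the complement of one, and can be computed from $\GG$.
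\end{theorem}

\begin{proof}
For $n\le n_1$ put $d=n^2H^2$ and $N=d+1$. Consider a subscheme $Y\subset\PP^N$ defined by forms of degree $d$, and closed immersions $\PP^1\to Y$ of degrees $nH\cdot v$ with images $C_v$, such that:
\begin{enumerate}
\item[(a)] the set $Y\cap\{x_0=0\}$ is the union of the $C_v$;
\item[(b)] $Y$ is smooth of dimension two at each point of this set;
\item[(c)] $\sum C_v$ is an SNC-divisor with the same underlying graph as $\GG$;
\item[(d)] $x_0$ vanishes to order exactly $nh_v$ along $C_v$.
\end{enumerate}
A realization gives such data by \ref{Bound}. Indeed, $\varphi(X)$ has degree $d$, so it spans a linear space of dimension at most $d+1$. It is cut out by forms of degree $d$, as a set, and as a scheme at its smooth points \cite[Theorem 1]{Mu2}.

Conversely, given such data, exactly one irreducible component of $Y$ meets the connected curve $\bigcup C_v$. Resolve its singularities, which lie away from this curve. Intersecting the divisor of $x_0$ with $C_v$ gives $\sum_u nh_uC_u\cdot C_v=nH\cdot v$, whence $C_v^2=w_v$. So we get a realization. In the same way, affine realizations exist if and only if there are such data with (b) holding at all points of $Y$.

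All these conditions are first-order formulas in the coefficients, and can be written down. This needs comment only for (b) and (d). At a point where the Jacobian matrix of the equations has rank $N-2$, suitable $N-2$ of them define a smooth surface germ. By B\'ezout's theorem, another equation vanishes on this germ as soon as it vanishes there to order greater than $d^{N-1}$. So (b) is a condition on jets of known order. So is (d), since the order along $C_v$ is the least order at a point of $C_v$.

Thus each existence statement is a computable sentence in the language of rings. Effective elimination of quantifiers for algebraically closed fields turns it into a Boolean combination of sentences ``$p=0$'', with $p$ prime.
\end{proof}

\noindent\textbf{Solution to Problem~\ref{Decision}.}
\emph{If $\GG$ is positive, compute $\Char(\GG)$ by \ref{Compute}. Otherwise $\GG$ is geometric, in characteristic zero.}

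\smallskip
For the last assertion, take $H$ as in \ref{Positive}. If $\lambda=0$, then $H\cdot v=0$ for all $v$. Winters' theorem \cite{Win} says that in characteristic zero such a connected configuration, with multiplicities $h_v$, is a fibre of a morphism from a smooth projective surface to a curve. If $\lambda<0$, attach to each vertex $v$ exactly $-H\cdot v$ new leaves of weight $-h_v$ and multiplicity one. The enlarged graph has $\lambda=0$, and a realization of it contains one of $\GG$.

\section{Surfaces with a given fundamental group at infinity}\label{SecGroup}

In this section $k=\C$. A smooth affine surface $V$ is the interior of a compact manifold. The boundary $M(V)$, oriented as the boundary of a neighborhood of the divisor at infinity, is a closed connected $3$-manifold. The \emph{fundamental group at infinity} is $\pi_1^\infty(V)=\pi_1(M(V))$. It depends only on the homeomorphism type of $V$.

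\begin{theorem}\label{Finite}
For every group $\Gamma$, the smooth affine surfaces $V$ with $\pi_1^\infty(V)\cong\Gamma$ form finitely many families.
\end{theorem}

For the proof we need two lemmas on plumbing. We use \cite{AFW} and \cite[Chapter VI]{Jaco} for standard facts on $3$-manifolds.

\begin{para}
A \emph{plumbing graph} \cite{Ne1} is a finite connected nonempty graph, possibly with loops and multiple edges. Each edge has a sign, and each vertex has a weight and a closed connected surface, which for us is never the projective plane. A plumbing graph $\GG$ defines a closed oriented $3$-manifold $M(\GG)$. The boundary of an NC-completion of $V$ gives a plumbing graph with $M(\GG)=M(V)$. Here all signs are $+$, and the surface and weight of a vertex are the normalization of the curve and the degree of its normal bundle.

A vertex is a \emph{node} if its surface is not a sphere or its degree is at least three, loops counting twice. A vertex is \emph{linear} if it is not a node and has no loop. We call $\GG$ \emph{reduced} if all its linear vertices have weight at most $-2$.
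\end{para}

\begin{para}\label{Pieces}
Let $\GG$ be reduced and have a node. Removing the nodes leaves chains. Such a chain is a \emph{tail} or a \emph{bridge} according as it is attached to the nodes by one edge or by two. An edge with both ends at nodes counts as an empty bridge. The determinant of a chain is that of the negative of its matrix, and is $1$ for the empty chain.

Each bridge gives a torus in $M(\GG)$, and these tori cut $M(\GG)$ into Seifert fibred \emph{pieces}, one for each node $u$. The base of the piece is the surface of $u$, with a hole for each end of a bridge and a cone point for each tail. The order of the cone point is the determinant of the tail. Moreover (see \cite[\S5]{Ne1}):
\begin{enumerate}
\item[(a)] A tail is determined by the Seifert invariant of its singular fibre.
\item[(b)] A bridge is determined by the two fibre slopes on its oriented torus. Their intersection number is the determinant of the bridge, so they are distinct.
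\item[(c)] Fill each boundary torus of the piece of $u$ along the fibre slope of the other side. The resulting closed Seifert manifold has Euler number $e_u=w_u+\sum q/p$. The sum is over the tails and ends of bridges at $u$; $p$ is the determinant of the chain, and $q$ that of the chain without its first vertex ($q=0$ if it is empty). One has $0\le q/p<1$.
\end{enumerate}
So the oriented manifold, with its tori and fibrations, determines $\GG$ up to signs.
\end{para}

\begin{lemma}\label{Reduced}
\begin{enumerate}
\item For each closed oriented $3$-manifold $M$, only finitely many reduced graphs $\GG$ satisfy $M(\GG)\cong M$.
\item Let $\TT$ be a reduced tree of spheres with at least two nodes and no tail of determinant $2$, and let $\GG$ be reduced. If $M(\GG)\cong M(\TT)$, then $\GG\cong\TT$ up to signs. If $M(\GG)\cong-M(\TT)$, then $\GG$ is a tree of spheres whose nodes and bridges correspond to those of $\TT$, with the numbers $e_u$ negated.
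\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\GG$ is a chain, its determinant is the order of $H_1(M)$, and this bounds its length and weights.

Let $\GG$ be a cycle without nodes, with weights $-b_1,\dots,-b_\ell$. Then $M$ is a torus bundle with monodromy $\pm A$, where $A=\prod\left(\begin{smallmatrix}b_i&1\\-1&0\end{smallmatrix}\right)$. Some double cover of $M$ has first homology $\Z\oplus\operatorname{coker}(A^2-1)$. As $M$ has finitely many double covers, the torsion of this cokernel is bounded. Since $\det(A^2-1)=4-(\tr A)^2$, the trace of $A$ is bounded. If $\ell=1$ then $\tr A=b_1$. If $\ell\ge2$ then all $b_i\ge2$, the trace increases with each $b_i$, and $\tr A\ge2+\ell(\max b_i-2)$. If all $b_i=2$, the torsion has order $2\ell$. So there are finitely many cycles.

Suppose that $\GG$ has a node but no bridge. Then $M$ is Seifert fibred, and the base is not a sphere with at most two cone points. A closed manifold has only finitely many such fibrations up to isomorphism, so \ref{Pieces} applies.

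Finally, suppose that there is a bridge. Every base orbifold has negative Euler characteristic, except for the disc with two cone points of order $2$. Call the piece over this disc $Q$. Thus the tori are incompressible and $M$ is irreducible. The fibration of each piece is unique up to isotopy, except that $Q$ has exactly one other, which is a circle bundle over the M\"obius band.

Whenever the fibrations on the two sides of a torus can be made to agree by refibring the adjacent copies of $Q$, do so and erase the torus. These choices do not conflict, since $Q$ has only one boundary torus. What remains is the JSJ decomposition of $M$ with fibrations of its pieces, or else a Seifert fibration of $M$ which is not over a sphere. Up to homeomorphism there are finitely many possibilities for this.

By \ref{Pieces}(b), each erased torus bounds a refibred copy of $Q$. So the original decomposition is specified by a system of disjoint M\"obius bands in the base orbifolds, away from the cone points. There are finitely many such systems, up to homeomorphisms which are the identity near the boundary and the cone points. These homeomorphisms lift to fibred homeomorphisms which preserve orientation and are the identity on the boundary. So \ref{Pieces} leaves finitely many possibilities for $\GG$.

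(2) No piece of $M(\TT)$ is a copy of $Q$. So the pieces are the JSJ pieces, there are at least two of them, and their unique fibrations have planar bases of negative Euler characteristic. In particular $M(\GG)$ is not a lens space, a torus bundle or a Seifert manifold, so $\GG$ has a bridge. No torus of $M(\GG)$ is erased in the above procedure, since no JSJ piece fibres over a nonorientable base. So the tori and fibrations of $\GG$ are those of $\TT$. Now apply \ref{Pieces}, noting that Euler numbers change sign with the orientation.
\end{proof}

\begin{lemma}\label{Completion}
Every smooth affine surface has an NC-completion whose graph $\GG$ satisfies one of the following conditions.
\begin{enumerate}
\item[(i)] $\GG$ is reduced.
\item[(ii)] There is a vertex $s$ of weight $0$ such that each component $B$ of $\GG\setminus\{s\}$ is a tree of spheres joined to $s$ by one edge. Each $B$ is either a single vertex of weight $0$, or reduced and negative definite, and the first case occurs.
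\item[(iii)] There are linear vertices $v_1,\dots,v_m$ $(m\ge1)$ of weight $0$ and degree two, all with the same neighbors $s_1,s_2$. Either $s_1=s_2$, or $w_{s_2}=0$. Let $\GG'$ be obtained by deleting the $v_i$ and merging $s_1,s_2$ into one vertex $s$ of weight $w_{s_1}$, whose surface is obtained from theirs by attaching $m$ tubes. Then $\GG'$ is reduced.
\end{enumerate}
\end{lemma}

In case (iii), the operations R3--R5 of \cite[Proposition 2.1]{Ne1} give $M(\GG')\cong M(\GG)$, for suitable signs and attachments of the tubes. In case (ii), operation R6 shows that $M(\GG)$ is the connected sum of $2g_s$ copies of $S^1\times S^2$ and of the $M(B)$, with one vertex of weight $0$ omitted.

\begin{proof}
A linear vertex of weight $-1$ can be blown down without losing normal crossings. So, if (i) fails for all completions, some completion has a linear vertex of nonnegative weight. If this vertex is isolated, its weight is positive. Blowing up points on it, we obtain a completion with a linear vertex of weight $0$ and degree one or two.

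Suppose first that some completion has such a vertex $v$ of degree one, and choose it with the fewest components. In the ruling defined by $v$, the neighbor $s$ is a section and all other components lie in fibres. So each $B$ is a tree of spheres, joined to $s$ by one edge, at a component of multiplicity one. By \ref{Rulings}, a $(-1)$-curve in $B$ would be a linear vertex of $\GG$, and blowing it down would contradict our choice. Hence $B$ is a smooth fibre, or has all weights at most $-2$ and is a proper part of a fibre. Elementary transformations make $w_s=0$, and (ii) holds.

Now suppose that no completion has a linear vertex of weight $0$ and degree one. Choose a completion, and a linear vertex $v$ of weight $0$ and degree two, with the fewest components. Subject to this, maximize the number $m$ of such vertices which have the same neighbors $s_1,s_2$ as $v$. If $s_1\ne s_2$, make $w_{s_2}=0$ by elementary transformations. All components other than $s_1,s_2$ lie in fibres of the ruling defined by $v$. None of them is linear of weight $-1$, by our choice, and those of weight $0$ are smooth fibres. Therefore:
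\begin{equation}\tag{$*$}
\parbox{.85\linewidth}{\it a linear vertex not adjacent to $v$ either has weight at most $-2$, or has weight $0$ and the same neighbors as $v$.}
\end{equation}
So $\GG'$ is reduced unless $s$ is linear. Assume that it is. Then $m=1$, and $s_1,s_2$ are distinct nonadjacent spheres without loops whose degrees add up to at most $4$. Neither has degree one, since we could then give it weight $0$. So both are linear of degree two. Now $s_2$ has weight $0$, so $(*)$ holds with $s_2$ in place of $v$. If $s_1$ had weight $0$ and the same neighbors as $s_2$, then $m=1$ would not be maximal. So $w_{s_1}\le-2$, and $\GG'$ is reduced.
\end{proof}

\begin{proof}[Proof of \ref{Finite}]
By geometrization, only finitely many closed oriented $3$-manifolds have fundamental group $\Gamma$ \cite[\S2.1]{AFW}. So we may fix $M=M(V)$. We claim that there are finitely many possibilities for the graph $\GG$ of \ref{Completion}.

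In case (i) this is \ref{Reduced}. In case (ii), each $M(B)$ is either $S^1\times S^2$ or a singularity link which is prime and different from $S^3$ \cite[Theorems 1 and 2]{Ne1}. The prime decomposition of $M$ therefore bounds $g_s$ and the number of the $B$, and \ref{Reduced} leaves finitely many choices for each $B$. In case (iii) there are finitely many $\GG'$. The Euler characteristic of the surface of $s$ bounds $m$ and the genera of $s_1,s_2$, so each $\GG'$ comes from finitely many $\GG$.

Blow up the singular points of the boundary components. Then $V$ comes from an affine realization of one of finitely many decorated graphs, and \ref{Families} completes the proof.
\end{proof}

\section{Trees associated to line arrangements}\label{SecTrees}

\begin{definition}\label{Pattern}
A \emph{pattern} is a sequence $\Pat=(P_0,\dots,P_r)$, $r\ge2$, of partitions of $\{1,\dots,n\}$, each with at least two blocks, such that any two distinct elements lie in a common block of exactly one $P_t$. A \emph{drawing} of $\Pat$ over a scheme $B$ consists of lines $F_0,\dots,F_r,L_1,\dots,L_n$ in $\PP^2_B$, distinct in every fibre, such that:
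\begin{enumerate}
\item the $F_t$ contain a common section $O$, which is disjoint from the $L_i$;
\item the sections $L_i\cap F_t$ and $L_j\cap F_t$ are equal if $i,j$ lie in the same block of $P_t$, and are disjoint otherwise.
\end{enumerate}
\end{definition}

For any three lines of a drawing, the pattern tells whether they are concurrent. There are four lines of which no three are concurrent: take $L_1$, $L_2$ and two of the $F_t$ which avoid $L_1\cap L_2$. Putting any four such lines in standard position, we see that drawings up to projective transformations are represented by a scheme $R(\Pat)$ of finite type over $\Z$.

\begin{definition}\label{Tree}
The weighted tree $\TT(\Pat)$ is defined as follows.
\begin{itemize}
\item A vertex $S$ of weight $-1$ is joined to vertices $F_0,\dots,F_r$.
\item For $t\ge1$, the weight of $F_t$ is $-|P_t|$. For each block $\beta\in P_t$, a vertex $E_{t,\beta}$ of weight $-1-|\beta|$ is joined to $F_t$. For each $i\in\beta$, a chain $C_{t,i}$ of $i+t$ vertices of weight $-2$ is joined by one end to $E_{t,\beta}$.
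\item For each block $\beta\in P_0$ with $|\beta|\ge2$, a vertex $E_{0,\beta}$ of weight $-1$ is joined to $F_0$. The weight of $F_0$ is minus the number of these blocks.
\item There are leaves $L_1,\dots,L_n$. If $i$ belongs to such a block $\beta$, then $L_i$ is joined to $E_{0,\beta}$ and we put $\epsilon_i=1$. Otherwise $L_i$ is joined to $F_0$ and we put $\epsilon_i=0$. The weight of $L_i$ is
\[
1-\epsilon_i-\sum_{t=1}^r(i+t+2).
\]
\end{itemize}
For $t\ge1$, let $B_t$ be the branch at $S$ which contains $F_t$.
\end{definition}

\begin{para}\label{Construct}
A drawing $p$ gives a realization $(X_p,D_p)$ of $\TT(\Pat)$. Blow up $O$, creating $S$. Blow up the point of $F_t$ corresponding to each vertex $E_{t,\beta}$. For each $t\ge1$ and each $i$, blow up $i+t+1$ more times the point where the strict transform of $L_i$ meets the total transform of $F_t$. The first $i+t$ curves so created form $C_{t,i}$; call the last one $A_{t,i}$. Let $D_p$ consist of the lines and of all exceptional curves except the $A_{t,i}$. Its graph is $\TT(\Pat)$. The construction works over any base.

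The lines through $O$ give a ruling of $X_p$, and $f=F_0+\sum E_{0,\beta}$ is a fibre. As $f^2=0$ and $f\cdot S=1$, the tree is positive. A curve disjoint from $D_p$ would lie in a fibre. But a curve in a fibre is a component of $D_p$, or some $A_{t,i}$, or a whole fibre, and each of these meets $D_p$. So the realization is affine.
\end{para}

\begin{theorem}\label{Moduli}
Let $\Pat$ be a pattern and $\TT=\TT(\Pat)$.
\begin{enumerate}
\item Every realization of $\TT$ over $k$ is obtained from some $(X_p,D_p)$, $p\in R(\Pat)(k)$, by blowings-up away from the divisor.
\item $R(\Pat)$ is a fine moduli scheme for the affine realizations of $\TT$.
\item The map $p\mapsto X_p\setminus D_p$ is a bijection from $R(\Pat)(\C)$ onto the set of isomorphism classes of smooth complex affine surfaces $V$ with $\pi_1^\infty(V)\cong\pi_1(M(\TT))$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \ref{Moduli}(1)]
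Let $(X,D)$ be a realization. After blowing down the $E_{0,\beta}$, the curve $F_0$ has weight $0$. It defines a ruling for which $S$ and the $L_i$ are sections. The branches $B_1,\dots,B_r$ lie in fibres, and in distinct ones because they meet $S$ in distinct points. In each fibre, blow down all components which do not meet $S$. This gives a morphism $X\to\F_1$ which is an isomorphism near $S$. The images of the $L_i$ are sections disjoint from $S$. So they are distinct lines of $\PP^2$ avoiding the image $O$ of $S$, and the $F_t$ are distinct lines through $O$.

We determine the centres of blowing-up, including infinitely near ones, which lie on $B_t$. Regard $B_t$ as rooted at $F_t$. On $\F_1$ the curve $F_t$ has weight $0$, so exactly $|P_t|$ centres lie on it. Its $|P_t|$ children meet it in distinct points, and so they are contracted to distinct points of it. Hence these points are all the centres on $F_t$, and each child is the strict transform of the exceptional curve of one of them.

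The same argument applies to each child $E_{t,\beta}$. It is created with weight $-1$, so exactly $|\beta|$ centres lie on it, and it has $|\beta|$ children, which are contracted to distinct points of it. The argument continues along each chain $C_{t,i}$. The last vertex of $C_{t,i}$ carries exactly one centre. This is not a point of the preceding curve, whose centres are all accounted for. Call its exceptional curve $A_{t,i}$.

Let $X_0$ be obtained from $\F_1$ by the blowings-up just found and by those which create the $E_{0,\beta}$. Then $X$ dominates $X_0$. The fibre of $X_0$ containing $B_t$ consists of $B_t$ and $A_{t,1},\dots,A_{t,n}$. The components of $B_t$ have the same weights on $X_0$ as on $X$, so $X\to X_0$ is an isomorphism near $B_t$.

It follows that on $X_0$ the section $L_i$ is disjoint from $B_t$. So it meets $A_{t,\sigma_t(i)}$ for a unique index $\sigma_t(i)$. The line $L_i$ then passes through the $\sigma_t(i)+t+2$ centres which lead to this curve. Two distinct lines have intersection number one and cannot share two centres. Hence each $\sigma_t$ is a permutation of $\{1,\dots,n\}$.

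The weight of $L_i$ on $X_0$ is $1-\epsilon_i-\sum_t(\sigma_t(i)+t+2)$, and it is at least the weight on $X$. Therefore
\[
\sum_{t=1}^r\sigma_t(i)\le ri\qquad(1\le i\le n).
\]
For $i=1$ this forces $\sigma_t(1)=1$ for all $t$, and by induction $\sigma_t(i)=i$ for all $t$ and $i$.

Consequently, for $t\ge1$, the point $L_i\cap F_t$ is the centre which creates $E_{t,\beta}$, where $i\in\beta$. The incidences on $F_0$ can be read directly from the tree. So the lines form a drawing $p$ of $\Pat$, and $X_0=X_p$. All components of $D$ have the same weights on $X_0$ as on $X$, so $X\to X_0$ is an isomorphism near $D$.
\end{proof}

\begin{proof}[Proof of \ref{Moduli}(2)]
An affine realization has no complete curve away from $D$, so it is some $(X_p,D_p)$. On it, $A_{t,i}$ is the only $(-1)$-curve having its intersection numbers with the components of $D$, because any such curve lies in a fibre.

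Consider a family of affine realizations over $B$. The normal bundle of a $(-1)$-curve has no cohomology. So the relative Hilbert scheme of the curves $A_{t,i}$ is \'etale over $B$ and bijective on geometric points, hence isomorphic to $B$. Thus each $A_{t,i}$ extends uniquely to a relative $(-1)$-curve.

A relative $(-1)$-curve is the exceptional divisor of the blowing-up of a section in a smooth family, compatibly with base change. So we can undo the blowings-up of \ref{Construct} over $B$. A relative curve which meets the contracted one transversally does so along a section, and its image contains the centre. We therefore obtain a $\PP^2$-bundle with lines satisfying the conditions of \ref{Pattern} as schemes. Four lines in general position trivialize the bundle uniquely, and we get a $B$-point of $R(\Pat)$. This construction is inverse to \ref{Construct}.
\end{proof}

\begin{proof}[Proof of \ref{Moduli}(3)]
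The vertices $S$, $F_t$ and $E_{0,\beta}$ are nodes, and all other weights are at most $-2$. So $\TT$ is reduced. Its tails are the $L_i$, of weight at most $-8$, and chains with at least two vertices. So \ref{Reduced}(2) applies. By \ref{Pieces}(c) we have $e_{F_1}<0$ and $e_{F_2}<0$, and no bridge joins $F_1$ to $F_2$.

Let $\GG$ be reduced with $M(\GG)\cong-M(\TT)$. Then $\GG$ is a tree with two nodes $u$ which have $e_u>0$ and are not joined by a bridge. Project these two vertices orthogonally to the span of the linear vertices, that is, subtract their components in that span. This gives two orthogonal vectors whose squares are the numbers $e_u$. As signs are irrelevant on a tree, we conclude:
\begin{equation}\tag{$**$}
\parbox{.85\linewidth}{\it a reduced graph with boundary $\pm M(\TT)$ is either $\TT$, or a tree of spheres with at least two positive eigenvalues.}
\end{equation}
In both cases it has a positive eigenvalue.

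Let $\pi_1^\infty(V)\cong\pi_1(M(\TT))$. Since $M(\TT)$ is aspherical, $M(V)\cong\pm M(\TT)$ \cite[\S2.1]{AFW}. Let $\GG$ be as in \ref{Completion}. In case (ii), $M(V)$ would be $M(B)$ for a reduced negative definite $B$, contrary to $(**)$.

In case (iii), $\GG'$ is a tree of spheres by $(**)$, so $m=1$, $s_1\ne s_2$ and $\GG$ is a tree. The vertices $v_1,s_2$ span a hyperbolic plane. Its orthogonal complement has a basis consisting of $s_1-s_2$, the vectors $u-v_1$ for the other neighbors $u$ of $s_2$, and the remaining vertices. Up to signs, the form on this basis is that of $\GG'$. So $\GG$ has two positive eigenvalues, which is impossible.

Thus we are in case (i), and $\GG=\TT$ by $(**)$ and the Hodge Index Theorem. By (1), $V\cong X_p\setminus D_p$ for some $p$.

It remains to show that $V$ determines $p$. Given an isomorphism $X_p\setminus D_p\cong X_{p'}\setminus D_{p'}$, let $X_p\leftarrow W\to X_{p'}$ be its minimal resolution. If $W\to X_{p'}$ is not an isomorphism, its last blowing-up creates a linear vertex of weight $-1$ in the boundary of $W$. By minimality this is the strict transform of a component of $D_p$, which then has degree at most two and weight at least $-1$. As $\TT$ is reduced, there is no such component. By symmetry, the isomorphism extends to the completions.

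Finally, $\TT$ has no nontrivial automorphism. The leaves $L_i$ have weights different from each other, since $r\ge2$, and from those of all other leaves. So they are fixed, and hence so are $F_0$ and $S$. The leaves of $B_t$ are at distances $t+3,\dots,t+n+2$ from $S$, so they are fixed as well. Thus the isomorphism respects the labels of the components, and $p=p'$ by (2).
\end{proof}

\section{Universality}\label{SecUniv}

\begin{theorem}\label{Birational}
Let $Z$ be an integral variety over $\Q$. There is a weighted tree $\TT$ whose affine realizations in characteristic zero have a dense open subscheme $U\subseteq Z$ as fine moduli scheme. Moreover, $U(\C)$ parametrizes bijectively the isomorphism classes of all smooth complex affine surfaces with fundamental group $\pi_1(M(\TT))$ at infinity.
\end{theorem}

\begin{proof}
By \ref{Moduli}, it suffices to find a pattern $\Pat$ such that $R(\Pat)_\Q$ is a dense open subscheme of $Z$. We may assume that $Z\subseteq\A^m_\Q$ is defined by equations $f_l=g_l$, where $f_l,g_l$ have nonnegative integer coefficients. Let $z_1,\dots,z_m$ be the coordinates in the function field $K$ of $Z$. We construct a finite set of lines in $\PP^2_K$, following von Staudt.

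Start with the line at infinity and the lines $x=0$, $y=0$, $x+y=1$. Let $O$ be the point at infinity of $x=0$. Add the lines $x=z_j$. Each further line will be the join of two distinct intersection points of earlier lines.

First we get $x=1$, $y=1$ and $y=x$. By means of the point $(a,a)$, each of the lines $x=a$ and $y=a$ gives the other. From $y=a$ we get $y=ax$, through $(0,0)$ and $(1,a)$. From this line and $y=b$ we get the parallel $y=ax+b$ through $(0,b)$. Intersecting it with $x=c$ gives $y=ac+b$, and so $x=ac+b$. These steps are valid for $a,b,c$ in any ring. Using them, construct all the lines $x=f_l(z)$ and $x=g_l(z)$.

Lastly, join $O$ to every intersection point of two lines not through $O$. Call the lines through $O$ the $F_t$, and the others the $L_i$. The $L_i$ are not concurrent, since they include $y=0$, $y=1$ and $y=x$. So the arrangement is a drawing of a pattern $\Pat$.

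Consider any drawing of $\Pat$ over a $\Q$-scheme, with the first four lines in the above position. The line corresponding to $x=z_j$ contains $O$ and differs from the line at infinity, so it is $x=\zeta_j$ for a function $\zeta_j$ on the base. The drawing has the same incidences and non-incidences as the arrangement over $K$. So every other line is obtained by the same joins, and its coefficients are given by fixed polynomials in $\zeta$.

Hence $\zeta$ identifies $R(\Pat)_\Q$ with a locally closed subscheme of $\A^m_\Q$. It is the locus where these polynomials define lines, where two constructions of the same line agree, and where the conditions of \ref{Pattern} hold. As $x=f_l(z)$ and $x=g_l(z)$ are the same line, we have $f_l(\zeta)=g_l(\zeta)$. So $R(\Pat)_\Q$ is a subscheme of $Z$. It contains the generic point and $Z$ is integral, so it is open and dense.
\end{proof}

\begin{remark}
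If $Z$ is geometrically irreducible, $U(\C)$ is connected and all these surfaces are diffeomorphic. Then $U(\C)$ is the set of all affine algebraic structures, up to isomorphism, on one topological $4$-manifold.
\end{remark}

If free parameters are allowed, one can reach all points of an arbitrary scheme over $\Z$. We use Mn\"ev's theorem in the following form \cite[Th\'eor\`eme I.14]{Laf}; an explicit construction is given in \cite{Car}. For every affine scheme $Z$ of finite type over $\Z$, there is a matroid of rank three, with four elements in general position, whose scheme of realizations in the plane modulo $\mathrm{PGL}_3$ is an open subscheme of some $Z\times\A^N$ which surjects onto $Z$.

\begin{theorem}\label{Stable}
From an affine scheme $Z$ of finite type over $\Z$ one can construct a positive weighted tree $\TT$ with these properties:
\begin{enumerate}
\item the affine realizations of $\TT$ have a fine moduli scheme, which is open in some $Z\times\A^N$ and surjects onto $Z$;
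\item $\TT$ is geometric over $k$ if and only if $Z(k)\ne\varnothing$.
\end{enumerate}
\end{theorem}

\begin{proof}
Regard the realizations of the matroid as arrangements of lines, and discard repeated lines. Let the lines be $L_1,\dots,L_n$. Let $\beta_0,\dots,\beta_r$ be the maximal sets of indices of at least two concurrent lines, and let $P_t$ consist of $\beta_t$ and singletons. This is a pattern $\Pat$.

A drawing of $\Pat$ is a realization of the matroid together with a point $O$, which must avoid the $L_i$ and all lines through two of their intersection points. One of the $L_i$ is fixed by the normalization, so $O$ ranges over a nonempty open subset of $\A^2$. Hence $R(\Pat)$ is open in $Z\times\A^{N+2}$ and surjects onto $Z$. Now apply \ref{Moduli}.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item The sets $\Char(\TT)$, for positive weighted trees $\TT$, are exactly the finite sets of primes and their complements. The same holds for $\Chara(\TT)$.
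\item Every singularity of finite type over $\Z$ occurs, up to smooth parameters, on the moduli scheme of affine realizations of some weighted tree.
\item Hilbert's tenth problem over $\Q$ reduces to deciding whether a weighted tree has an affine realization defined over $\Q$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), use \ref{Compute}, and apply \ref{Stable} to $\Spec\Z/(m)$ and $\Spec\Z[1/m]$. Assertion (2) is immediate from \ref{Stable}. For (3), note that a nonempty open subset of $\A^N_\Q$ has a rational point. So the fine moduli scheme of \ref{Stable} has a rational point if and only if $Z$ has one.
\end{proof}

\begin{remark}
A negative solution of Hilbert's tenth problem over $\Q$ is announced in \cite{OAI}. Granting it, the analogue of \ref{Compute} for affine realizations over $\Q$ fails, even for trees. Nothing else in this paper depends on \cite{OAI}.
\end{remark}

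\begin{thebibliography}{99}

\bibitem{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-manifold groups}, European Math. Soc., 2015.

\bibitem{BNP} R.~I. Baykur, A.~N\'emethi and O.~Plamenevskaya, \emph{Stein fillings vs.\ Milnor fibers}, arXiv:2403.12216.

\bibitem{Car} D.~Cartwright, \emph{Lifting matroid divisors on tropical curves}, Res. Math. Sci. \textbf{2} (2015); arXiv:1502.03759.

\bibitem{Dai} D.~Daigle, \emph{Classification of weighted graphs up to blowing-up and blowing-down}, arXiv preprint, May 2003.

\bibitem{FKZ} H.~Flenner, S.~Kaliman and M.~Zaidenberg, \emph{Birational transformations of weighted graphs}, Affine algebraic geometry, Osaka Univ. Press, 2007, 107--147.

\bibitem{Goo} J.~E. Goodman, \emph{Affine open subsets of algebraic varieties and ample divisors}, Ann. of Math. \textbf{89} (1969), 160--183.

\bibitem{GS} R.~V. Gurjar and A.~R. Shastri, \emph{The fundamental group at infinity of affine surfaces}, Comment. Math. Helv. \textbf{59} (1984), 459--484.

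\bibitem{Jaco} W.~Jaco, \emph{Lectures on three-manifold topology}, CBMS Regional Conf. Ser. 43, Amer. Math. Soc., 1980.

\bibitem{dJvS} T.~de Jong and D.~van Straten, \emph{Deformation theory of sandwiched singularities}, Duke Math. J. \textbf{95} (1998), 451--522.

\bibitem{KM} J.~Koll\'ar and T.~Matsusaka, \emph{Riemann--Roch type inequalities}, Amer. J. Math. \textbf{105} (1983), 229--252.

\bibitem{Laf} L.~Lafforgue, \emph{Chirurgie des grassmanniennes}, CRM Monograph Ser. 19, Amer. Math. Soc., 2003.

\bibitem{LV} S.~H. Lee and R.~Vakil, \emph{Mn\"ev--Sturmfels universality for schemes}, arXiv:1202.3934.

\bibitem{MM} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964), 668--684.

\bibitem{Miy} M.~Miyanishi, \emph{Open algebraic surfaces}, CRM Monograph Ser. 12, Amer. Math. Soc., 2001.

\bibitem{Mn} N.~E. Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346, Springer, 1988, 527--543.

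\bibitem{Mu1} D.~Mumford, \emph{Lectures on curves on an algebraic surface}, Princeton Univ. Press, 1966.

\bibitem{Mu2} D.~Mumford, \emph{Varieties defined by quadratic equations}, Questions on algebraic varieties (C.I.M.E., Varenna, 1969), Cremonese, 1970, 29--100.

\bibitem{Ne1} W.~D. Neumann, \emph{A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. \textbf{268} (1981), 299--344.

\bibitem{Ne2} W.~D. Neumann, \emph{On the topology of curves in complex surfaces}, Topological methods in algebraic transformation groups, Progr. Math. 80, Birkh\"auser, 1989, 117--133.

\bibitem{OAI} OpenAI, \emph{Hilbert's tenth problem over the rational numbers}, preprint, September 2026, github.com/openai/math.

\bibitem{PZ} A.~Perepechko and M.~Zaidenberg, \emph{Automorphism groups of rigid affine surfaces: the identity component}, arXiv:2208.09738.

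\bibitem{PS} O.~Plamenevskaya and L.~Starkston, \emph{Unexpected Stein fillings, rational surface singularities, and plane curve arrangements}, arXiv:2006.06631.

\bibitem{Ram} C.~P. Ramanujam, \emph{A topological characterisation of the affine plane as an algebraic variety}, Ann. of Math. \textbf{94} (1971), 69--88.

\bibitem{Vak} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\bibitem{Win} G.~B. Winters, \emph{On the existence of certain families of curves}, Amer. J. Math. \textbf{96} (1974), 215--228.

\end{thebibliography}

\end{document}
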